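# Dynamic maximal matching against an adaptive adversary in subpolynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a maximal matching in a fully dynamic $n$-vertex graph in $n^{o(1)}$ amortized update time against an adaptive adversary. The best previous bound against such an adversary was $n^{1/2+o(1)}$. The algorithm is randomized, and the adversary may see its entire state. It builds on the temporal aggregation and random-walk repair used by Haeupler and Paramonov for expander routing.

## 1. Introduction

A graph $G$ on $n$ vertices, initially without edges, undergoes edge insertions and deletions. We must explicitly maintain a maximal matching.

If the updates are fixed in advance, the amortized update time can be made $O(\log n)$ [BGS] and even $O(1)$ [Sol]. These algorithms rely on the adversary rarely deleting a matched edge. An *adaptive* adversary sees the matching and can delete a matched edge every time. The known bounds in that setting are polynomial:

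| Authors | Update time | Type |
|---|---|---|
| Neiman, Solomon [NS] | $O(\sqrt m)$ for $m$ edges | deterministic |
| Bernstein, Bhattacharya, Kiss, Saranurak [BBKS] | $\tilde O(n^{8/9})$ | deterministic |
| Bernstein, Bhattacharya, Kiss, Saranurak [BBKS] | $\tilde O(n^{3/4})$ | randomized |
| Chuzhoy, Khanna, Song [CKS] | $n^{1/2+o(1)}$ | deterministic |

To our knowledge, the last bound is the best known even with randomization. For maximal independent set and maximal clique, a polynomial gap between the two adversaries is unavoidable under standard conjectures [BBFKS]. Whether maximal matching has such a gap was open. We show that it does not.

**Theorem 1.** For every constant $c$ there is a randomized algorithm with $\tilde O(n)$ initialization time and the following guarantee. Let an adversary make up to $n^c$ updates, choosing each with full knowledge of the algorithm's state and past random bits. With probability at least $1-n^{-c}$, the algorithm explicitly maintains a maximal matching after every update, in amortized update time
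$$2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}=n^{o(1)}.$$

We do not obtain a deterministic, worst-case or polylogarithmic bound.

**Outline.** The algorithm has levels with decreasing degree bounds. Each level packs the dense parts of its graph into *blocks*. These are near-regular bipartite expanders, which we keep perfectly matched. The remaining vertices, together with a few random *delegates* of each block, induce a sparse graph and pass to the next level.

A passed vertex that still has high degree becomes a *client*. It keeps only a sample of its edges and must be matched. When a client is matched to a vertex inside a block, a delegate takes that vertex's place in the block. At the last level all degrees are $n^{o(1)}$.

**Sources of ideas.** Two ideas come from Haeupler and Paramonov's expander routing [HP1].

- *Temporal aggregation*, introduced in [HP2], ensures that all random choices currently in force were made at only a few moments. Static load bounds then survive an adaptive adversary. We use it for the blocks, delegates and sampled edges (Sections 5 and 6).
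- A route can be built from two short random walks, called *legs*, joined through an untouched part of an older routing structure. We use a recursive, directed version to find augmenting paths (Section 4).

Matching all high-degree vertices so that only a sparse graph remains is the strategy of [BBKS, CKS]. Random alternating walks appear in [GKK, BBKS]. Hierarchies for routing in expanders appear in [GKS, BPS], and nested batches of updates in [NSW]. Regularizing a graph by sampling vertices is familiar from extremal graph theory [PRS].

## 2. Preliminaries

Assume $n$ is large, and put
$$\ell=\lceil\log_2 n\rceil,\qquad L=\lceil(\ell/\log_2\ell)^{1/3}\rceil,\qquad R=\ell^{L},\qquad K=R^{30L}.$$
Then $K^L\ge n^{30}$ and $L=o(\ell)$. For every constant $C$ we have $C^L\ell^C=R^{o(1)}$. The update time claimed in Theorem 1 is $K^{O(1)}$.

"W.h.p." means with probability $1-n^{-c'}$ for an arbitrarily large constant $c'$, conditional on everything that happened earlier. There are polynomially many such events, so we may assume that all of them hold.

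Sets are stored in balanced search trees that support sampling. Weights are stored with $O(\log n)$ bits; rounding errors are absorbed by the $O(1/K)$ terms below.

In a weighted graph, degrees are weighted, $\operatorname{vol}S$ is the total degree of $S$, and $\partial S$ is the set of edges leaving $S$. The *conductance* is $\min_S w(\partial S)/\min(\operatorname{vol}S,\operatorname{vol}\bar S)$.

A *$p$-sample* is a random set that contains each element with probability at most $p$ and is generated in one of two ways: by independent coins, or as a union of independent uniform subsets of prescribed sizes of disjoint sets.

We use the following known results.

**(F1) Chernoff bounds.** For numbers $c_v\in[0,\gamma]$, the sum of $c_v$ over a $p$-sample is w.h.p. at most $2p\sum_v c_v+O(\gamma\ell)$. We also use the usual two-sided bounds.

**(F2) Matrix Bernstein [Tro].** Consider independent positive semidefinite matrices of dimension at most $n$ and norm at most $\gamma\le1/\ell$, whose expected sum is $\preceq I$. W.h.p. their sum is within $O(\sqrt{\gamma\ell})$ of its expectation in operator norm.

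**(F3) Mixing [Mih].** Let $P$ be an $s\times s$ doubly stochastic matrix with diagonal entries at least $1/2$. If $P(A,\bar A)\ge\Phi|A|$ whenever $|A|\le s/2$, then $|P^j(u,v)-1/s|\le e^{-\Omega(\Phi^2j)}$.

**(F4) Expander decomposition [SW, Theorem 1.2].** There is $\phi_*=\ell^{-O(1)}$ with the following property. Given a graph with $m$ edges and minimum degree $d$, we can w.h.p. find in time $m\ell^{O(1)}$ vertex-disjoint subgraphs containing at least $m/2$ edges, each with conductance at least $\phi_*$ and minimum degree at least $\phi_*d$.

The degree bound holds because [SW] measures volumes by the original degrees. To get failure probability $n^{-c'}$ when $m$ is small, repeat until the output passes a check of its edge count, degrees and spectral gaps, the last by the power method. By Cheeger's inequality this changes only the exponent in $\phi_*$.

**(F5) Expander pruning [SW, Theorem 1.3].** Let an unweighted graph, with loops allowed, have $m$ edges and conductance at least $\phi$. Delete $k\le\phi m/10$ edges. Given adjacency-list access, in time $O(k\phi^{-2}\log m)$ we can find a vertex set of volume at most $8k/\phi$ whose removal leaves conductance at least $\phi/6$. Here edges to the removed set are kept as loops.

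## 3. Near-regular expanders

Throughout this section $\Delta\ge K^{10}$.

**Lemma 2 (thinning).** Let a weighted bipartite graph have degrees $d(v)$ and conductance $\phi\ge1/R$. Let $q(v)\in(0,1]$ satisfy
$$\tfrac12\le \frac{d(v)}{q(v)}\le2\qquad\text{and}\qquad \frac{w(uv)}{q(u)q(v)}\le K^{-4}.$$
Keep each vertex $v$ independently with probability $q(v)$, and give each surviving edge the weight $w(uv)/(q(u)q(v))$. W.h.p. every kept vertex has degree $(1\pm1/K)\,d(v)/q(v)$, and the conductance is at least $\phi/49$.

*Proof.* Let $X,Y$ be the sides. First sample only $Y$, dividing the weights at each kept $v$ by $q(v)$. Its degree becomes exactly $d(v)/q(v)$. For $u\in X$ we have
$$w(uv)/q(v)\le 2K^{-4}d(u).\tag{1}$$
By Chernoff bounds, the degrees in $X$ change by a factor $1\pm\delta$, where $\delta=O(\sqrt\ell/K^2)$.

For $v\in Y$ let $a_v\in\mathbb R^X$ be its vector of edge weights. Put
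$$\mathcal L_v=\operatorname{diag}(a_v)-\frac{a_va_v^{\top}}{d(v)},\qquad f(A)=\sum_{v}\mathbf 1_A^{\top}\mathcal L_v\mathbf 1_A=\sum_v\frac{a_v(A)\,a_v(X\setminus A)}{d(v)}.$$
Let $\psi\le1$ be the minimum of $f(A)/\min(\operatorname{vol}A,\operatorname{vol}(X\setminus A))$ over $\emptyset\ne A\subsetneq X$.

The lightest cut $S$ with $S\cap X=A$ has weight $\sum_v\min(a_v(A),a_v(X\setminus A))$, which lies in $[f(A),2f(A)]$. Hence $\psi\ge\phi/2$. Conversely, $\operatorname{vol}S\le2\operatorname{vol}(S\cap X)+w(\partial S)$, and the same holds for $\bar S$. Hence every weighted bipartite graph has conductance at least $\psi/3$.

Sampling replaces $\mathcal L_v$ by $\mathcal L_v/q(v)$ with probability $q(v)$, and by $0$ otherwise. Let $D$ be the diagonal matrix of degrees in $X$. Since $0\preceq\mathcal L_v\preceq\operatorname{diag}(a_v)$, inequality (1) lets us apply (F2) to these matrices conjugated by $D^{-1/2}$. Thus every $f(A)$ changes by $O(\delta)\operatorname{vol}A$. As $f(A)=f(X\setminus A)$, the value $\psi$ changes by $O(\delta)=o(\phi)$. The new conductance is therefore at least $\phi/7$.

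Now sample $X$ in the same way. The analogue of (1) holds because the degrees in $Y$ are now at least $1/2$. ∎

**Lemma 3 (sparse deletions).** Let a bipartite graph have degrees $1\pm o(1)$ and weights at most $K^{-4}$. Delete any subset of a $p$-sample of its vertices, where $K^{-2}\le p=o(1)$. W.h.p. each side loses an $O(p)$ fraction of its vertices, each survivor loses $O(p)$ degree, and the conductance drops by $O(p)$.

*Proof.* Each side has at least $K^4/2$ vertices, so the first two claims follow from (F1). For the third, the cut around a set $S$ of survivors loses weight $O(p)|S|=O(p)\operatorname{vol}S$, and volumes only decrease. ∎

To *balance* a bipartite graph is to delete a uniformly random subset of its larger side so that the sides become equal. If the degrees are $1\pm\varepsilon$, the deleted set is an $O(\varepsilon)$-sample, because both sides have the same total degree.

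**Lemma 4 (extraction).** Let $F$ be a simple bipartite graph with $m$ edges, maximum degree at most $\Gamma\le\Delta$, and at most $m/d$ vertices, where $d\ge\Delta/K^2$. In time $m\ell^{O(1)}$ we can w.h.p. find vertex-disjoint weighted subgraphs such that:

1. Each has equal sides, degrees $1\pm O(1/K)$, conductance $\ell^{-O(1)}$, and weights in $[1/\Delta,K^5/\Delta]$.
2. Together they contain $\Omega(m/\Gamma)$ vertices from each side of $F$.
3. Their vertices lie in a set that picks each $v$ independently with probability at most $\deg_F(v)/\Gamma$.

*Proof.* Repeatedly remove vertices of degree below $d/2$, and then apply (F4). The pieces contain at least $m/4$ edges and have minimum degree at least $d_0=\phi_*d/2$. Note that $\Gamma/d_0^2\le K^5/\Delta\le K^{-5}$.

In each piece, give every edge weight $1/\Gamma$ and apply Lemma 2 with $q(v)=\deg(v)/\Gamma$, where $\deg$ is the degree in the piece. The new weights are $\Gamma/(\deg u\deg v)\in[1/\Delta,K^5/\Delta]$.

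A piece with $m'$ edges keeps in expectation $m'/\Gamma\ge d_0^2/\Gamma\ge K^5$ vertices on each side, and w.h.p. at least half as many. Finally, balance each piece and apply Lemma 3. ∎

**Lemma 5 (weighted pruning).** Let $B$ have degrees in $[1/2,2]$, weights at least $1/\Delta$, and conductance at least $\phi$. Delete edges of total weight $W=o(\phi|V(B)|)$. In time $\Delta W\ell^{O(1)}/\phi^2$ we can remove $O(W/\phi)$ vertices so that the remaining vertex set $V'$ satisfies
$$w(S,V'\setminus S)=\Omega(\phi)\min(|S|,|V'\setminus S|)\qquad\text{for all }S\subseteq V'.$$

*Proof.* We store $B$ together with an unweighted copy. In it, each edge $e$ is replaced by $\lceil\Delta w(e)\rceil\le2\Delta w(e)$ paths of length two, and each original vertex has $\Delta$ loops. The copy has size $O(\Delta)$ per original vertex and conductance $\Omega(\phi)$.

Delete the $O(\Delta W)$ corresponding edges and apply (F5). Original vertices have degree at least $\Delta$, so $O(W/\phi)$ of them are removed. Given $S$, put each surviving midpoint on the side of a surviving neighbor. The resulting cut has at most $2\Delta w(S,V'\setminus S)$ edges. By (F5) it has $\Omega(\phi)\Delta\min(|S|,|V'\setminus S|)$ edges. ∎

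## 4. Perfect matchings in a changing expander

Let a weighted bipartite graph $J$ evolve in rounds, possibly depending on our past random choices. A *change* inserts or removes one edge, or one vertex with all its edges. Weights may be altered for free. Let $\varepsilon=R^{-4}$ and $K^4/2\le s_0\le n$.

**Proposition 6.** Suppose that after every round:

- the sides of $J$ have a common size $s\in[s_0/3,s_0]$;
- all degrees are $1\pm\varepsilon$, and the conductance is at least $1/R$;
- given a vertex $u$, in time $\ell^{O(1)}$ we can draw each edge $uv$ with probability $w(uv)/(1+\varepsilon)$, drawing nothing otherwise.

Then w.h.p. we can maintain a perfect matching of $J$ in amortized time $K^{O(1)}$ per change. A round with $c$ changes alters $R^{O(1)}c$ matching edges. Creating $J$ counts as $2s_0$ changes.

*Proof.* Let $X,Y$ be the sides. Extend the current matching to a bijection $\mu:Y\to X$ by pairing the unmatched vertices arbitrarily. Let $D$ be the digraph on $X$ with an arc $u\to\mu(v)$ for each edge $uv$.

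We *touch* a vertex of $X$ when it enters or leaves $J$, is an endpoint of an edge change, or gets a new partner under $\mu$. An arc persists as long as neither end is touched. Each change causes $O(1)$ touches and creates $O(1)$ unmatched vertices.

We will find a walk of length at most $R^4$ between any two vertices of $D$, in amortized time $K^{O(1)}$ per query and per touch. This suffices. Let $u=\mu(v)$ be unmatched. Draw a neighbor $u'$ of $v$, find a walk from $u$ to $u'$, and append the arc $u'\to u$. Cut the walk at the first arc that uses an unmatched vertex of $Y$, and erase loops before that arc. The result is an augmenting path from $u$. Augmenting alters $O(R^4)$ edges and causes $O(R^4)$ touches.

**Legs.** Let $A(u,\mu(v))=w(uv)$ and $Q=\frac12(I+A/(1+\varepsilon))$. The row and column sums of $Q$ lie in $[1-\varepsilon,1]$. A *leg* is a random walk of $\lambda=R^3$ steps according to $Q$; it is aborted with the missing probability. A *reverse leg* uses $Q^\top$. We claim that
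$$\frac1{2s}\le Q^\lambda(u,u')\le\frac2s\qquad\text{for all }u,u'\in X.\tag{2}$$

Choose $E\ge0$ so that $P=Q+E$ is doubly stochastic. The row and column sums of $E$ are at most $\varepsilon$. For $S\subseteq X$ with $|S|\le s/2$,
$$P(S,\bar S)=\frac{P(S,\bar S)+P(\bar S,S)}2\ge\frac{w(\partial(S\cup\mu^{-1}S))}{4(1+\varepsilon)}\ge\frac{|S|}{3R}.$$
By (F3), all entries of $P^j$ are $(1\pm o(1))/s$ once $j\ge(\lambda-1)/2$. Entrywise,
$$0\le P^\lambda-Q^\lambda\le\sum_{j<\lambda}P^jEP^{\lambda-1-j}.$$
In each summand one of the two powers has entries at most $2/s$, so the summand has entries at most $2\varepsilon/s$. Since $\lambda\varepsilon=1/R$, claim (2) follows.

The column sums of every $Q^j$ are at most one. So if one leg starts from each of several distinct vertices, the expected number of them that visit a given vertex is at most $\lambda+1$. The same holds for reverse legs.

**Clusters.** Let $N_0=\lfloor s_0/3\rfloor$ and $N_{j+1}=\lfloor N_j/(16K)\rfloor$. Stop at the first $g$ with $N_g\le K^2$. Then $g\le L$, and $N_jK^j\ge s/R$ for all $j\le g$.

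Tier $j$ consists of $N_j$ *clusters*. A cluster has a root, an *in-set* and an *out-set*, both of size $K^j$. It implicitly stores a walk from each vertex of its in-set to the root, and from the root to each vertex of its out-set. Within a tier, the roots are distinct, the in-sets are disjoint, and the out-sets are disjoint.

A cluster *depends* on certain vertices, including all vertices of its walks. It is *live* until one of them is touched. Tier $0$ consists of $N_0$ single vertices, each depending on itself.

To build tier $j+1$, suppose that at least $N_j/2$ clusters of tier $j$ are live. Choose $N_{j+1}$ live ones as *centers*. From the root of each live cluster run $K^2$ legs. Take the first leg that ends in the in-set of a center, and assign the cluster to that center.

By (2), each leg succeeds with probability at least $N_{j+1}K^j/(2s)\ge1/(2RK)$, so w.h.p. every live cluster is assigned. Also by (2), a successful leg selects any given center with probability at least $1/(4N_{j+1})$. Each center therefore receives at least $(2-o(1))K$ clusters in expectation, and w.h.p. at least $K$. It keeps exactly $K$ as its *in-children*. It gets $K$ *out-children* in the same way, using reverse legs and out-sets.

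Each center yields a new cluster with the same root. Its in-set is the union of the in-sets of the in-children. A vertex of this set walks to the root of its child, follows that child's leg into the center's in-set, and then walks to the center's root. The out-set is symmetric. By induction, stored walks in tier $j$ have length at most $(2^j-1)\lambda$. We find the in-set or out-set containing a vertex by following pointers from children to parents.

The new cluster depends on the vertices of its $2K$ legs, and on everything its center and children depend on. W.h.p. each vertex lies on $O(K^2\lambda)\le K^3$ of the legs just sampled. Each tier-$j$ cluster is used at most three times. So if at most $o_j$ tier-$j$ clusters depend on any one vertex, we can take $o_{j+1}=3o_j+K^3$. Hence one touch kills at most $K^4$ clusters per tier. We find them through per-vertex lists of legs and the pointers between tiers.

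**Queries.** Before a query, find the lowest tier $j$, if any, with fewer than $N_j/2$ live clusters. Rebuild it and all higher tiers, in time $N_jK^{O(1)}$. At least $N_j/(2K^4)$ touches have occurred since tier $j$ was last built, so the amortized cost is $K^{O(1)}$ per touch.

Now take a live cluster of tier $g$. Its in-set and out-set have size $K^g\ge s/(RK^2)$. By (2), within $K^3$ attempts we w.h.p. find a leg from the source into the in-set, and a reverse leg from the target into the out-set. Join them through the root. The resulting walk has length at most $2^{L+1}\lambda\le R^4$. ∎

## 5. Reducing the degree

### 5.1 Instances

Let $\Delta_0$ be the least power of $K$ that is at least $n$. Put
$$\Delta_{i+1}=\frac{R^{13}\Delta_i}{K},\qquad z_0=\frac{\Delta_0}{\ell},\qquad z_{i+1}=\frac{z_i}{K\ell^2},\qquad \sigma_i=\frac{\ell^{7i}}{R^{13}}.$$
Let $h$ be the first index with $\Delta_h<K^{10}$. Then $h\le L$, and for all $i\le h$,
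$$\Delta_i\ge K^9,\qquad \Delta_i/\sqrt K\le z_i\le\Delta_i/\ell,\qquad R^{-13}\le\sigma_i\le R^{-6}.$$

A *level-$i$ instance* has a vertex set, contained in $V(G)$, that is divided into *ordinary* vertices and *clients*. It has two kinds of *links*.

- *Edges* form a simple graph of maximum degree at most $\Delta_i$ on the ordinary vertices.
- *Arcs* go from a client to any other vertex, and no two are parallel. Every client has between $z_i$ and $2z_i$ outgoing arcs. Every vertex has at most $\sigma_iz_i$ incoming arcs.

A *solution* is a set of vertex-disjoint links that covers every client and at least one end of every edge. The instance $I_0$ is $G$, with no clients. Its solutions are exactly the maximal matchings.

For the rest of this section fix $i<h$. Write $I,\Delta,z,\sigma$ for level $i$, and use primes for level $i+1$. Put
$$a=\Delta/K,\qquad\tau=\sigma z/K\ge48\Delta/K^2.$$

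### 5.2 Blocks and the next instance

We keep vertex-disjoint *blocks*. A block is a weighted bipartite graph with equal sides whose edges are links of $I$. Its vertices are its *members*. A vertex in no block is *loose*.

When a block is created, with sides of size $s_0$, each side is split into $\lceil s_0/K\rceil$ *groups* of at most $K$ members. Groups persist even if they lose members. Every group has a *delegate*, which is a member on the same side but not necessarily in the group. Different groups have different delegates.

Loose vertices and delegates are *passed down*. Let $\pi(v)=v$ if $v$ is passed down. Otherwise let $\pi(v)$ be the delegate of $v$'s group. Each fiber of $\pi$ has at most $K+1$ elements.

Let $U$ be the set of passed-down ordinary vertices, and let $H$ be the graph of edges of $I$ inside $U$. The instance $I'$ has the following form.

- Its vertices are the passed-down vertices. Clients of $I$ remain clients. Some vertices of $U$, called *hubs*, also become clients.
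- Its edges are all edges of $H$ between non-hubs. Each such edge is its own *origin*.
- Each arc $(x,r)$ has an *origin*, which is a link of $I$ from $x$ to a vertex $v$ with $\pi(v)=r$. If $v\ne r$, we call $v$ *open*.

Given a solution $M'$ of $I'$, define the *active* members of each block as follows. Start with the non-delegates. For each arc $(x,r)\in M'$ whose origin ends at $v\ne r$, deactivate $v$ and activate $r$. The two sides then have equally many active members, and every inactive member is a delegate or is open.

**Lemma 7 (lifting).** The origins of the links of $M'$, together with a perfect matching on the active members of each block, form a solution of $I$.

*Proof.* The map $\pi$ sends the ends of an origin to the ends of its link, so the origins are vertex-disjoint. By construction none of their ends is active. So the union is a matching.

It covers every non-delegate member. It also covers every vertex covered by $M'$, because a replaced head $r$ becomes active. In particular it covers all clients of $I$. Every edge of $I$ has an end that is a non-delegate member, or has an end that is a hub, or is an edge of $I'$. In each case one of its ends is covered. ∎

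### 5.3 Processing a batch

Initially every instance has $n$ ordinary vertices, all loose, and no links. For now, suppose that $G$ undergoes only $L$ batches of updates. Section 6 removes this restriction.

Following origins, each link descends from an edge of $G$. In our construction, an arc is the origin of at most one arc. An edge is the origin of at most one edge or of at most two arcs. So an edge of $G$ has at most two descendants per level.

Suppose a batch updates $k$ edges of $G$. We say that a vertex set $T$ *accounts for* the resulting change to an instance if:

- every vertex that appears, disappears, or switches between ordinary and client is in $T$;
- the tail of every new arc is in $T$;
- every inserted or deleted link with no end in $T$ descends from one of the $k$ updated edges.

There are at most $2k$ links of the last kind.

When a client becomes loose, we will mark some of its arcs as *discarded*. The *usable* arcs are the non-discarded arcs leaving loose clients and all arcs leaving delegates. For a sufficiently large constant $C$, we maintain the following invariants after $b$ batches.

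- **(I1)** Each block has sides of size at least $(1-2b/R)s_0$, degrees $1\pm C^b\ell R^{-6}$, conductance at least $C^{-b}\ell^{-C}$, and weights in $[1/\Delta,R^{2b}K^5/\Delta]$.
- **(I2)** Each member has total edge weight at most $R^{-5}$ to delegates and open members.
- **(I3)** Every subgraph of $H$ has a vertex of degree at most $\ell a$.
- **(I4)** Every passed-down client of $I$ has at least $z/2$ usable arcs. Every vertex is the head of at most $\ell^3\tau$ usable arcs.

Since $b\le L$, invariant (I1) gives degrees $1\pm R^{-5}$, conductance at least $R^{-1/2}$, and weights at most $K^6/\Delta\le K^{-4}$.

**Proposition 8.** Suppose $I$ is a level-$i$ instance after each batch, and $T$ accounts for its change in the current batch. W.h.p., in time $K^{O(1)}(\Delta|T|+k)$, we can restore (I1)–(I4) and update $I'$ to a level-$(i+1)$ instance. The change to $I'$ is accounted for by a set $T'$ with
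$$\Delta'|T'|\le R^{O(1)}\Delta|T|+K^{O(1)}k.\tag{3}$$

*Proof.* There are five steps, all using fresh randomness. A vertex is *waiting* if it is temporarily neither loose nor a member. A delegate that leaves its block stops being a delegate.

#### Step 1: repair the blocks

A vertex is *dirty* if it is in $T$ or received at least $a$ new edges in this batch. There are at most $\Delta|T|+k$ new edges, so the number of dirty vertices is
$$O(K|T|+Kk/\Delta).\tag{4}$$
Dirty vertices become waiting, as do all vertices that leave a block in this step. Vertices no longer in $I$ are then dropped.

Consider a block with $d_B$ dirty members and $k_B$ other deleted links, where $d_B+k_B>0$. Let $W$ be the total weight of those links and of all links at dirty members. Then $W\le2d_B+k_BK^6/\Delta$.

If $W>s_0/R^3$, dissolve the block. This releases at most $2R^3W$ vertices. Otherwise, let $\phi$ be the conductance bound from (I1) and do the following.

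1. Delete those links and apply Lemma 5. This removes $O(RW)$ vertices, including the dirty members, which are now isolated. The remainder has degrees and conductance $\Omega(\phi)$. Its vertices have lost $O(RW)$ degree in total.
2. If a survivor $v$ lost degree at least $1/K$, let $q(v)$ be its new degree divided by its old degree. Otherwise let $q(v)=1$. Then $q(v)\ge1/R$. Apply Lemma 2.
3. Balance the block.

Thinning restores every degree to within $O(1/K)$ of its old value, and multiplies each weight by a factor in $[1,R^2]$. By Lemmas 2 and 3, the whole step worsens the bounds on the degree error and the conductance by constant factors only.

Only $O(KRW)$ vertices have $q(v)<1$, and only they need coins or reweighting. Thinning removes $O(RW+\ell)$ vertices by (F1). It removes none unless $W=\Omega(1/(KR))$. Balancing removes no more vertices than were already removed. So the block loses at most $s_0/R$ vertices.

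Whether or not the block is dissolved, the number of vertices leaving it is at most
$$R^{O(1)}d_B+K^{O(1)}k_B/\Delta.\tag{5}$$
The additive $\ell$ is absorbed by the first term if $d_B\ge1$. If $d_B=0$, it occurs only when $W=\Omega(1/(KR))$, and is then absorbed by the second term. The time spent on the block is $K^{O(1)}(\Delta d_B+k_B)$.

#### Step 2: place the waiting clients

Let $X$ denote the current set of waiting clients. We work in rounds. In a round with parameter $\rho$, every vertex has at most $\rho z$ incoming arcs from $X$. The first round has $\rho=\sigma$, and $\rho$ is halved after each round.

A round repeats the following iteration until $X$ is empty.

1. Call a vertex *heavy* if it has more than $\tau$ incoming arcs from $X$. Every $x\in X$ with at most $z/2$ arcs to heavy vertices becomes loose. Exactly those arcs of $x$ are marked as discarded.
2. If fewer than half of the clients became loose, take the arcs from the remaining ones to heavy vertices. Keep at least a quarter of these arcs so that no vertex is both a tail and a head; the method of conditional expectations finds such a set. Apply Lemma 4 with $\Gamma=2z$ and make the outputs blocks. Their members stop being waiting or loose, and are *evicted* from any earlier block.

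At the end of the round, balance every block that suffered an eviction. The vertices removed by balancing become waiting.

*One iteration.* Suppose it starts with $N$ clients. There are at most $2zN/\tau$ heavy vertices. If part 2 runs, its graph has at least $zN/16$ edges and at most $3zN/\tau$ vertices. So Lemma 4 applies with $d=\tau/48$, and it places $\Omega(N)$ clients. A round therefore has $O(\ell)$ iterations.

*One round.* If $\rho z\le\tau$, no vertex is heavy, all clients become loose, and the step ends. So there are at most $\log_2K+1\le\ell$ rounds, and below we may assume $\rho>\sigma/K\ge K^{-2}$.

Only heads can be evicted. By part 3 of Lemma 4, the vertices evicted in one iteration lie in a $\rho$-sample. By Lemma 3, each side of each block loses an $O(\rho\ell)$ fraction during the round. The final balancing therefore removes an $O(\rho\ell)$-sample. By (F1), the number of arcs from the new waiting clients into any vertex is at most
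$$O(\rho\ell)\,\sigma z+O(\ell)\le\rho z/2.$$
This justifies halving $\rho$.

*All rounds.* The values of $\rho$ sum to at most $2\sigma$. By Lemma 3, the degrees, the conductance and the relative side sizes of each block drop by $O(\sigma\ell)=O(\ell R^{-6})$ in total. Together with Step 1 and Lemma 4, this gives (I1).

New blocks have equal sides. So in each round the number of evictions is at most the initial size of $X$. Balancing removes at most one vertex per eviction. Hence $X$ does not grow from one round to the next. In total, the step moves $O(\ell)$ vertices per client that was waiting at its start.

#### Step 3: place the waiting ordinary vertices

Let $F$ consist of the edges with one end waiting and the other end waiting or loose. Its *core* is its maximal subgraph of minimum degree at least $a$.

Suppose the core is nonempty and has $N$ vertices. Take a bipartite subgraph of it with at least $aN/4$ edges. Apply Lemma 4 with $\Gamma=\Delta$ and $d=a/4$. Make the outputs blocks, remove their vertices from $F$, and repeat.

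Each iteration removes $\Omega(N/K)$ vertices from the core, so the core is empty after $O(K\ell)$ iterations. The remaining waiting vertices become loose. The final graph $F$ can be oriented with out-degrees below $a$.

The waiting vertices cover all edges of each new block. Since the block is near-regular, they form at least a quarter of its members. So this step moves $O(1)$ vertices per waiting vertex. It causes no evictions, and the new blocks satisfy (I1).

#### Step 4: appoint delegates

On each side of a block where some groups lack a delegate, choose a uniformly random set of non-delegate members of the required size. Assign them to those groups. By (I1), the new delegates form a $(3/K)$-sample. Their number is at most the number of vertices that left or entered blocks in this batch.

*Proof of (I3).* It suffices to orient $H$ with out-degrees $O(La)$.

First consider an edge with a delegate end, and fix such an end $v$. If the edge has been present since $v$ was appointed, orient it toward $v$. By (F1), each vertex has $O(a)$ neighbors appointed in any one batch, so these edges contribute $O(La)$ to each out-degree. Otherwise orient the edge away from $v$. There are fewer than $La$ such edges at $v$, because $v$ has not been dirty since its appointment.

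Now consider an edge between loose vertices. Look at the last batch in which it was inserted or one of its ends was waiting in Step 3. Either the edge belongs to the final graph $F$ of that batch, or it was inserted between two vertices that were not dirty. So each batch contributes at most $2a$ to each out-degree.

*Proof of (I4).* A client always has at least $z$ arcs, and at most $z/2$ are discarded. A passed-down client has gained no arcs since it became loose or was appointed, since that would have made it dirty.

Each iteration of Step 2 adds at most $\tau$ usable arcs into any vertex. By (F1), the appointments in one batch add $O(\sigma z/K)=O(\tau)$. The total over all batches is $O(L\ell^2\tau)\le\ell^3\tau$.

#### Step 5: update $I'$

Let $S$ be the set of vertices that, in this batch, were dirty, left or entered a block, or were appointed. By (4), (5) and the counts in Steps 2–4,
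$$|S|\le R^{O(1)}K|T|+K^{O(1)}k/\Delta.\tag{6}$$

Let $T_1=S\cup\pi_{\rm old}(S)$, where $\pi_{\rm old}$ is the map before the batch. Delete every arc of $I'$ that has an end in $T_1$ or whose origin was deleted. If a surviving arc $(x,r)$ has an origin ending at $v$, then $x,r,v\notin S$. So $x$ is still passed down and $\pi(v)=r$ still holds.

Define two more sets:

- $T_2$ contains the vertices of $U\setminus S$ that gained at least $\Delta'/(2L)$ edges in $H$.
- $T_3$ contains the clients of $I'$ outside $T_1$ that just lost at least $z'/L$ outgoing arcs.

Put $T'=T_1\cup T_2\cup T_3$. We *refresh* each passed-down vertex $x\in T'$ by deleting its outgoing arcs in $I'$ and applying one of the following rules.

**(a) $x\in U$ has degree at most $\Delta'/2$ in $H$.** Make $x$ ordinary in $I'$.

**(b) $x\in U$ has larger degree.** Make $x$ a hub. By (I3), we can orient the edges of $H$ at all refreshed hubs with out-degrees at most $\ell a=\ell\Delta'/R^{13}$. Each refreshed hub then has at least $\Delta'/4$ incoming edges. It independently picks a uniform set of $2z'$ of them. Each picked edge $xv$ becomes the origin of an arc $(x,v)$.

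**(c) $x$ is a client of $I$.** Let $Z$ contain each vertex independently with probability $1/K$. The same $Z$ serves all such clients in this batch, and its coins are tossed only when needed. W.h.p. each fiber of $\pi$ contains $O(\ell)$ vertices of $Z$, and at least $z/(4K)$ usable arcs of $x$ end in $Z$. Their heads have $\Omega(z/(K\ell))>2z'+1$ distinct images under $\pi$. Choose $2z'$ of these arcs $(x,v)$ with distinct images $\pi(v)\ne x$. Each becomes the origin of an arc $(x,\pi(v))$.

Finally, update the edges of $I'$ to be the edges of $H$ between non-hubs. By construction, $T'$ accounts for the change to $I'$.

*The degree bounds of $I'$.* An ordinary vertex of $I'$ had degree at most $\Delta'/2$ in $H$ at its last refresh, or initially. It has gained fewer than $\Delta'/(2L)$ edges in each batch since. So its degree is at most $\Delta'$.

A client had $2z'$ arcs at its last refresh and has lost fewer than $z'/L$ in each batch since. So it has at least $z'$ arcs.

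In one batch, rule (b) offers a given vertex to at most $\ell a$ hubs. Each picks it with probability at most $8z'/\Delta'$. So w.h.p. it gains $O(\ell z'/R^{13})$ incoming arcs. By (I4), rule (c) gives it $O(\ell^4\tau)$ incoming arcs. Since
$$\sigma'z'=\ell^5\tau\ge\ell^7z'/R^{13}$$
and $L=o(\ell)$, the total over all batches is at most $\sigma'z'$. Hence $I'$ is a level-$(i+1)$ instance.

*Proof of (I2).* Every delegate or open member was appointed, or belonged to $Z$, in some batch, and has stayed in the same block since. By (F1), the vertices chosen in these two ways in one batch had weight $O(1/K)$ from any given member. Each later batch multiplies weights by at most $R^2$. The total is $O(LR^{2L}/K)\le R^{-5}$.

*The size of $T'$.* Clearly $|T_1|\le2|S|$. A new edge of $H$ has an end in $S$ or is one of the $k$ updated edges. So (I3) gives
$$|T_2|\,\Delta'/(2L)\le\ell a\,(|T_2|+|S|)+2k.$$
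As $\ell a\le\Delta'/(4L)$, we get $|T_2|\le|S|+8kL/\Delta'$. The old in-degree bound of $I'$ gives
$$|T_3|\,z'/L\le\sigma'z'|T_1|+2k.$$
Thus $|T'|=O(|S|)+K^{O(1)}k/\Delta$. Combining this with (6) and $K\Delta'=R^{13}\Delta$ proves (3).

*Running time.* Every vertex has $O(\Delta)$ links. Apart from the block repairs already counted and the $O(k)$ individually changed links, we examine only the links at vertices of $T'$, each $K^{O(1)}$ times. The total is $K^{O(1)}(\Delta|T|+k)$. ∎

At level $0$ we can take $T=\emptyset$. Iterating (3) gives
$$\Delta_i|T|\le R^{O(L)}K^{O(1)}k=K^{O(1)}k$$
for the set $T$ at every level $i$. Therefore **a batch of $k$ updates is processed at all levels in time $K^{O(1)}k$.** This bound holds for each batch separately, with no amortization.

## 6. Proof of Theorem 1

### 6.1 Temporal aggregation

We arrange that the state of Section 5 is always the result of at most $L$ batches. After $t$ updates, define checkpoints $t_0=0$ and
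$$t_b=K^{L-b}\lfloor t/K^{L-b}\rfloor\qquad(1\le b\le L).$$
Batch $b$ is the net difference between the graphs at times $t_{b-1}$ and $t_b$. It has at most $K^{L-b+1}$ edges. For $b=1$ this holds because $n^2\le K^L$.

When update $t$ arrives, let $b$ be the least index such that $K^{L-b}$ divides $t$. The checkpoints before $t_b$ are unchanged, and $t_b=\dots=t_L=t$. Using a log of memory writes, undo the old batches $L,\dots,b$. Then process the new batch $b$ with fresh randomness. The later batches are empty.

Undoing a batch costs no more than processing it, up to a constant. Batch $b$ is processed at most once per $K^{L-b}$ updates. So the amortized time is $K^{O(1)}$.

Each batch is fixed before its coins are tossed. Every probability bound in Section 5 is therefore valid conditional on the entire past, whatever the adversary has seen. The invariants follow deterministically from the success of the at most $L$ batches currently in force.

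### 6.2 Maintaining the solutions

It remains to maintain a solution $M_i$ of each $I_i$. The solutions are never rolled back, and the construction of Section 5 does not depend on them.

Fix an update, and let $y$ be the time just spent undoing and processing batches. Then $O(y)$ vertices, links, block memberships and delegates have changed, and the log lists them. We repair $M_h,M_{h-1},\dots,M_0$ in this order.

**The last level.** Remove deleted links from $M_h$. This leaves $O(y)$ uncovered clients. We cover each such client $x_0$ by growing an alternating path.

At the client $x_j$, choose uniformly an outgoing arc $(x_j,v_j)$ whose head is not yet on the path. If $v_j$ is uncovered or is matched to an ordinary vertex, stop. Otherwise let $x_{j+1}$ be the client matched to $v_j$, and continue.

During the first $\ell$ steps, each arc of the current client is chosen with probability at most $2/z_h$. The path reaches a client only through that client's mate, which has at most $\sigma_hz_h$ incoming arcs. By induction,
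$$\Pr[x_j=x]\le(2\sigma_h)^j\qquad\text{for every }x\text{ and every }j\le\ell.$$
So the path stops within $\ell$ steps, except with probability $n(2\sigma_h)^\ell=n^{-\omega(1)}$.

Add the chosen arcs to $M_h$ and remove the old links that meet them. This covers $x_0$, uncovers no client, and uncovers at most one ordinary vertex.

Once all clients are covered, consider each ordinary vertex that has just become ordinary, become uncovered, or gained an edge. If it is uncovered, scan its at most $\Delta_h<K^{10}$ edges and match it to an uncovered neighbor if there is one. Now $M_h$ is a solution. The time and the number $c_h$ of changes to $M_h$ are both at most $K^{O(1)}y$.

**The other levels.** Suppose $M_{i+1}$ has been repaired with $c_{i+1}$ changes. We obtain $M_i$ from Lemma 7, so we need a perfect matching on the active members of each block.

Every inactive member is a delegate or is open. By (I1) and (I2), the graph on the active members has:

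- equal sides, of size between $s_0/3$ and $s_0$;
- degrees $1\pm2R^{-5}$;
- conductance at least $R^{-1/2}-O(R^{-5})\ge1/R$.

To draw a random edge in this graph, we draw one in the block and reject it if its other end is inactive. So Proposition 6 applies, and we run one copy of it per block. A block that is created, or restored by an undo, starts a new copy. Its size is already counted in $y$.

A change to $M_{i+1}$ alters the activity of at most two vertices. So the active graphs undergo $O(c_{i+1}+y)$ changes in total. By Proposition 6,
$$c_i\le R^{O(1)}(c_{i+1}+y),$$
and the amortized time is $K^{O(1)}(c_{i+1}+y)$.

Since $h\le L$ and $R^{O(L)}=K^{O(1)}$, every $c_i$ is at most $K^{O(1)}y$. The amortized time over all levels is also $K^{O(1)}y$. By Section 6.1, the values of $y$ over the first $t$ updates sum to $tK^{O(1)}$.

The solution $M_0$ is a maximal matching of $G$. A union bound over the polynomially many random steps gives the stated success probability. Finally,
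$$\log_2K=30L^2\log_2\ell=O\big(\log^{2/3}n\,(\log\log n)^{1/3}\big),$$
which proves Theorem 1. ∎
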